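# Rigorous finite-size scaling of the gap and bounds on the susceptibility of the two-dimensional $S=1/2$ XY model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive exact inequalities for the $S=1/2$ XY model on periodic $L\times L$ lattices. The susceptibility perpendicular to the XY plane obeys $\chi\le |E|/J^2$ at all temperatures and sizes, where $E$ is the internal energy per spin. The first excited level is the doublet with magnetization $\pm1$, and it lies at least $3J/(5L^2)$ above the ground state. Together with a known variational bound, this proves the $L^{-2}$ scaling of the gap predicted by effective Lagrangian theory. We also determine the long-wavelength structure factors, and the activated form of the finite-size susceptibility, up to constant factors.

## I. Introduction

Effective Lagrangian theory describes a finite planar magnet as a rigid rotor together with linearly dispersing spin waves [1,2]. On a square lattice of $N=L^2$ spins, it predicts for the lowest energy per spin at magnetization $j$

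$$E_j-E_0\simeq\frac{j^2}{2\chi L^4},\qquad \chi=\rho/c^2, \tag{1}$$

where $\rho$ is the spin stiffness and $c$ the spin-wave velocity. This description presupposes that the susceptibility $\chi$ stays finite as $L\to\infty$ and $T\to0$. Simulations can make that very plausible. They cannot exclude a slow divergence, or low-lying states that appear only on larger lattices.

We consider the $S=1/2$ XY model,

$$H=-J\sum_{\langle r,r'\rangle}\left(S^x_rS^x_{r'}+S^y_rS^y_{r'}\right). \tag{2}$$

Sandvik and Hamer [3] tested Eq. (1) by quantum Monte Carlo (QMC) calculations for $j=1$ and $L\le12$, and they obtained $\chi J=0.2096(2)$ from finite-temperature data. On the rigorous side, the ground state is known to be ordered [4,5]. Long-range order implies *upper* bounds on the rotor levels [6,7] and on the spin-wave energies [8].

Bounds in the other direction are harder to obtain. With an antiferromagnetic coupling $J_zS^z_rS^z_{r'}$, Gaussian domination gives $\chi\le{\rm const}/J_z$ [9], but this says nothing at $J_z=0$. Recent Lee-Yang methods bound the gap from below in proportion to an in-plane field [10,11], and these bounds vanish in zero field. For the model (2) we know of no earlier upper bound on $\chi$ that is uniform in $L$ and $T$, and of no lower bound of order $1/N$ on the gap.

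Our aim is to supply both. For every even $L\ge4$ we prove that

$$\chi(T)\le\frac{|E(T)|}{J^2}\quad\text{for all }T,\qquad\qquad \text{gap}=N(E_1-E_0)\ge\frac{3J}{5N}. \tag{3}$$

The first inequality becomes an equality as $T\to\infty$. The second has the correct power of $N$.

The method uses the loops formed by superposing two world-line configurations. These are analogues of double-dimer loops. Heeney, Lis, Ryan and Ueltschi [12] recently used this structure to prove Simon-Lieb and monotonicity inequalities for the quantum XY model, and path switching for the classical model appears in Ref. [13]. Treating the two halves of a lattice as two copies goes back to Messager and Miracle-Solé [14]. The new step here is to fold the lattice across a line of bonds. The exchanges across the fold then randomize the orientation of the loops at a rate fixed by the energy. We combine this with reflection positivity [9,15].

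Section II defines the quantities studied. The loop representation is set up in Sec. III and applied to the susceptibility in Sec. IV. The ground state is treated in Sec. V and finite temperatures in Sec. VI. Section VII summarizes the results and their limitations.

## II. Quantities considered

We set $J=1$ and $\beta=1/T$, and use periodic boundaries with even $L\ge4$. The energy per spin is $E=\langle H\rangle/N\le0$, and the conserved magnetization is $M=\sum_rS^z_r$. We write

$$\Delta_j=N(E_j-E_0)=\Delta_{-j}.$$

By the Perron-Frobenius theorem, the lowest state in each sector $M=j$ is unique and has positive amplitudes. The overall ground state is unique and has $j=0$ [16].

Following Anderson's argument [17], we split $H$ into $N/2$ stars, each a spin coupled to its four neighbors. The lowest eigenvalue of a star is $-\sqrt6/2$, so that

$$|E(T)|\le|E_0|\le\sqrt6/4. \tag{4}$$

Let $S^\alpha_{\bf q}=N^{-1/2}\sum_re^{i{\bf q}\cdot r}S^\alpha_r$, with ${\bf q}\in(-\pi,\pi]^2$. The static susceptibility is

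$$\chi({\bf q})=\sum_re^{i{\bf q}\cdot r}D(r),\qquad D(r)=\int_0^\beta d\tau\,\langle S^z_r(\tau)S^z_0(0)\rangle . \tag{5}$$

It is nonnegative, and $\chi\equiv\chi(0)=\beta\langle M^2\rangle/N$.

In the ground state we also consider

$$S({\bf q})=\langle S^z_{-\bf q}S^z_{\bf q}\rangle,\qquad g({\bf q})=\langle S^y_{-\bf q}S^y_{\bf q}\rangle,\qquad M_x^2=\langle X^2\rangle/N^2,$$

where $X=\sum_rS^x_r$. Kennedy, Lieb and Shastry [4] proved that there are positive constants $m_0$ and $C_0$ such that, for all sufficiently large even $L$,

$$M_x^2\ge m_0^2,\qquad g({\bf q})\le C_0/|{\bf q}|\quad({\bf q}\ne0). \tag{6}$$

The proof of Eq. (3) does not use Eq. (6). We need it only for the matching bounds. The notation $A\asymp B$ means that $A/B$ lies between two positive constants independent of $L$, ${\bf q}$ and $T$.

## III. Loop representation

Expanding $e^{-\beta H}$ in the $S^z$ basis expresses the partition function $Z(\beta)$ as a sum over periodic paths $s_r(\tau)=\pm1/2$. A path changes only through exchanges of antiparallel neighbors. Each exchange has weight $d\tau/2$, and there is no other weight. Time-ordered $S^z$ correlations are averages over these paths. Differentiating with respect to the coupling of one bond shows that the mean number of exchanges on it per unit time is $|E|/2$.

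Take two paths $s$ and $s'$ on the same graph and define

$$u=s+s',\qquad d=s-s'.$$

Then $d=\pm1$ where $u=0$, and $d=0$ elsewhere. An exchange on a bond $(r,r')$, in either path, changes $u_r$ by $\pm1$ and $u_{r'}$ by $\mp1$. At each of the two sites, therefore, a time interval with $u=0$ begins or ends. We join these two ends through the bond. The set where $u=0$ then becomes a collection of disjoint loops $\gamma$, determined by $u$ alone.

Direct each interval upward in time if $d=1$ and downward if $d=-1$. Since an exchange conserves $d_r+d_{r'}$, this gives each loop a consistent orientation.

Conversely, fix $u$, orient its loops arbitrarily, and put $s=(u+d)/2$ and $s'=(u-d)/2$. At each jump of $u$, the variables $d_r$ and $d_{r'}$ jump by opposite unit amounts, so exactly one of the two paths makes an exchange. The weight is $d\tau/2$ in either case. Hence, *for given $u$, all orientations of the loops have the same weight.* An $S^zS^z$ coupling would destroy this property.

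Let $w_\gamma$ be the winding number of $\gamma$ in the time direction, and let $\int Du$ denote the weighted sum over periodic $u$. The magnetizations of the two paths satisfy $M-M'=\sum_\gamma\pm w_\gamma$, with the signs given by the orientations, while $M+M'$ is fixed by $u$. By spin inversion symmetry,

$$Z(\beta)^2\langle\cos\theta M\rangle^2=\int Du\prod_\gamma2\cos(\theta w_\gamma). \tag{7}$$

A path of period $2\beta$ is a pair of paths on $[0,\beta]$ with $s(\beta)=s'(0)$ and $s'(\beta)=s(0)$. This is the swap construction familiar from Rényi entropies [18]. Now $u$ is periodic and $d$ is antiperiodic. A loop admits two such assignments of $d$ if it crosses $\tau=0$ an even number of times, and none otherwise. Thus

$$Z(2\beta)=\int Du\prod_\gamma2\cdot{\bf 1}[w_\gamma\text{ even}]. \tag{8}$$

At $\theta=\pi/2$, the integrand of Eq. (7) vanishes if any $w_\gamma$ is odd, and it never exceeds that of Eq. (8). Therefore

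$$\frac{Z(2\beta)}{Z(\beta)^2}\ge\left\langle\cos\frac{\pi M}{2}\right\rangle^2 . \tag{9}$$

Next let $Z_j$ be the partition function of the sector $j$, and restrict $u$ to $M+M'=0$. The orientations with $M=M'$ add up to $Z_0(\beta)^2$. Those $u$ whose loops are all even contribute at most $Z_0(2\beta)$ to this sum, by Eq. (8). If $u$ has an odd loop, reversing that loop maps the orientations with $M=M'$ injectively to orientations with $M\ne M'$. Hence

$$Z_0(\beta)^2\le Z_0(2\beta)+\sum_{j\ne0}Z_j(\beta)Z_{-j}(\beta). \tag{10}$$

Finally, let $a_j$ be the sum of all matrix elements of $e^{-\beta H}$ in the sector $j$. This is a sum over paths with free ends. For a pair of such paths, $M-M'$ is a sum of $K$ signs, one for each open line running from $\tau=0$ to $\tau=\beta$. If $M+M'=2j$, then $K$ is even. The numbers of orientations with $M-M'=2$ and with $M-M'=0$ are proportional to $\binom{K}{K/2+1}$ and $\binom{K}{K/2}$. Thus $a_{j+1}a_{j-1}\le a_j^2$.

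The lowest state of each sector has positive amplitudes, so $-\beta^{-1}\ln a_j\to NE_j$ as $\beta\to\infty$. It follows that $E_j$ is convex in $j$, and in particular

$$\Delta_j\ge|j|\Delta_1. \tag{11}$$

## IV. Bound on the susceptibility

Write $r=(x,y)$, and let $\bar r=(1-x,y)$ be its mirror image. Let $\Lambda$ be the half lattice $1\le x\le L/2$, and let $\partial\Lambda$ consist of the columns $x=1$ and $x=L/2$. A single path on the torus can be viewed as a pair of paths on $\Lambda$, namely $s_r$ and $s'_r=s_{\bar r}$.

The exchanges inside the two halves produce loops as in Sec. III. There are now also exchanges on the bonds $(r,\bar r)$ with $r\in\partial\Lambda$. Such an exchange is possible exactly where $u_r=0$. It leaves $u$ unchanged and reverses $d_r$, so it reverses the orientation of a loop at that point.

Fix $u$. Let $\ell$ be the total time that a given loop spends on $\partial\Lambda$. Reversals may be placed anywhere on this part of the loop, with weight $d\tau/2$ each, provided that their number is even. The loop therefore has weight $2\cosh(\ell/2)$, and different loops are independent. The mean number of reversals is $(\ell/2)\tanh(\ell/2)$, spread uniformly over the length $\ell$.

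Take a space-time point $p=(r,0)$ with $r\in\partial\Lambda$. Let $\ell_p$ be the value of $\ell$ for the loop through $p$, with $\ell_p=0$ if there is no such loop. The mean rate of exchanges on the bond $(r,\bar r)$ is $|E|/2$, and so

$$\langle\tanh(\ell_p/2)\rangle=|E|. \tag{12}$$

For fixed $u$, the values of $d$ on different loops are uncorrelated, because each loop can be reversed as a whole. Suppose that $p$ and $p'$ lie on the same loop and divide its boundary time into parts $a$ and $\ell-a$. The numbers of reversals on the two arcs are both even or both odd, and the two cases give opposite signs of $d(p)d(p')$. Hence

$$|\langle d(p)d(p')\rangle_u|=\frac{\cosh\frac a2\cosh\frac{\ell-a}2-\sinh\frac a2\sinh\frac{\ell-a}2}{\cosh\frac\ell2}=\frac{\cosh(\frac\ell2-a)}{\cosh\frac\ell2}. \tag{13}$$

Summing over all $p'$ on $\partial\Lambda$ amounts to integrating $a$ from $0$ to $\ell$, which gives $2\tanh(\ell/2)$. Averaging over $u$ and using Eq. (12), we obtain

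$$\sum_{r'\in\partial\Lambda}\int_0^\beta d\tau\,|\langle d_r(0)d_{r'}(\tau)\rangle|\le2|E|. \tag{14}$$

For $r=(1,0)$ and $r'=(1,y)$, the time integral of $\langle d_rd_{r'}\rangle$ equals $2[D(0,y)-D(1,y)]$. Fix $q_y$ and define the real numbers

$$G_n=\sum_ye^{iq_yy}D(n,y)=G_{L-n}.$$

Equation (14) then gives

$$G_0-G_1\le|E|. \tag{15}$$

To pass from this local bound to $\chi({\bf q})$ we use reflection positivity [9,15]. An exchange across the fold changes $s_r$ and $-s'_r$ by the same amount. Once the bonds, times and directions of all these exchanges are fixed, $s$ and $-s'$ are summed independently with identical weights. For any bounded functional $F$ of the path on $\Lambda$, therefore,

$$\left\langle F[s]\,\overline{F[-s']}\right\rangle\ge0. \tag{16}$$

Choosing $F=\sum_{x=1}^{L/2}b_x\sum_ye^{iq_yy}\int d\tau\,s_{(x,y)}(\tau)$ with real $b_x$ gives

$$\sum_{x,x'=1}^{L/2}b_xb_{x'}G_{x+x'-1}\le0.$$

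A real polynomial of degree at most $L-2$ that is nonnegative on the real line is a sum of two squares of polynomials of degree at most $L/2-1$. Consequently

$$\sum_{n=1}^{L-1}p_nG_n\le0\qquad\text{whenever}\qquad p(\lambda)=\sum_{n=1}^{L-1}p_n\lambda^{n-1}\ge0\ \text{ for all real }\lambda. \tag{17}$$

In particular $G_1\le0$. Also $G_0=L^{-1}\sum_{q_x}\chi({\bf q})\ge0$.

Now $\chi({\bf q})=G_0+\sum_{n=1}^{L-1}G_n\cos nq_x$. Since $e^{iLq_x}=1$, summing a geometric series gives

$$P(\lambda)\equiv\sum_{n=1}^{L-1}\lambda^{n-1}\cos nq_x=\frac{(1-\lambda)(1-\lambda^{L-1})-(1-\cos q_x)(1+\lambda^L)}{1-2\lambda\cos q_x+\lambda^2}. \tag{18}$$

Let $q_x\ne\pi$ and $\kappa=1/\cos^2(q_x/2)\ge1$. We claim that

$$p(\lambda)=P(\lambda)+\tfrac\kappa2(1+\lambda^{L-2})\ge0\quad\text{for all real }\lambda .$$

Because $p(\lambda)=\lambda^{L-2}p(1/\lambda)$ and $L$ is even, it suffices to consider $|\lambda|\le1$. For $q_x=0$, $P$ itself is nonnegative. Otherwise, the first term in the numerator of Eq. (18) is nonnegative and the denominator is at least $\sin^2q_x$. Hence

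$$P\ge-\frac{1+\lambda^L}{1+\cos q_x}\ge-\frac\kappa2(1+\lambda^{L-2}),$$

which proves the claim.

Applying Eq. (17) to $p$ gives $\chi({\bf q})\le G_0-\kappa G_1\le\kappa(G_0-G_1)$. With Eq. (15) we arrive at

$$\boxed{\ \chi({\bf q})\le\frac{|E(T)|}{\cos^2(q_x/2)}\ } \tag{19}$$

for all $T$ and all even $L\ge4$. The same bound holds with $q_y$ in place of $q_x$. At ${\bf q}=0$ this is the first inequality in Eq. (3).

We also have $G_0\le G_0-G_1\le|E|$. Averaging over $q_y$ bounds the local susceptibility:

$$D(0)\le|E(T)|. \tag{20}$$

## V. Ground state results

To bound the gap, we evaluate the preceding inequalities at $\beta_*=\sqrt6\,N$. Equations (4) and (19) give $\langle M^2\rangle\le1/4$. Since $M$ is an integer, $1-\cos(\pi M/2)\le M^2$, and Eq. (9) gives

$$Z(2\beta_*)/Z(\beta_*)^2\ge9/16.$$

The left side is the sum of the squared Boltzmann probabilities. It cannot exceed the largest of these probabilities, which is the ground state probability $p_0$. Thus

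$$p_0(\beta_*)\ge9/16. \tag{21}$$

The lowest states with $j=\pm1$ contribute $2p_0e^{-\beta_*\Delta_1}$ to $\langle M^2\rangle$. Hence $e^{-\beta_*\Delta_1}\le2/9$, or

$$\Delta_1\ge\frac{\ln(9/2)}{\sqrt6\,N}>\frac{3}{5N}. \tag{22}$$

No other excitation lies as low as $\Delta_1$. For $|j|\ge2$ this follows from Eq. (11), and for $j=\pm1$ from the uniqueness of the lowest state in the sector. For $j=0$, let $NE_0'$ be the second level of that sector. Then

$$Z_0(\beta)^2-Z_0(2\beta)\ge2e^{-\beta N(E_0+E_0')}.$$

By Eq. (11), the sum in Eq. (10) is $O(e^{-2\beta NE_1})$ as $\beta\to\infty$ at fixed $L$. Comparing the two exponents gives

$$N(E_0'-E_0)\ge2\Delta_1. \tag{23}$$

The first excited level is therefore exactly the doublet $j=\pm1$. This completes the proof of Eq. (3).

For the matching upper bound we recall the argument of Horsch and von der Linden [6]. The trial state $X|0\rangle$ has components only in the sectors $j=\pm1$, so

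$$\Delta_1\le\frac{\langle[X,[H,X]]\rangle}{2\langle X^2\rangle}=\frac{2\langle S^y_rS^y_{r'}-S^z_rS^z_{r'}\rangle}{NM_x^2},$$

where $r$ and $r'$ are neighbors. Rotating the two sublattices by $\pm\pi/2$ about the $x$ axis cannot lower the energy. This shows that $-\langle S^z_rS^z_{r'}\rangle\le\langle S^y_rS^y_{r'}\rangle=|E_0|/4$. Altogether,

$$\boxed{\ \frac35\le L^4(E_1-E_0)\le\frac{|E_0|}{M_x^2}\ } \tag{24}$$

By Eq. (6), the right side stays bounded as $L\to\infty$. The size dependence in Eq. (1) is thus exact for $j=1$, with no logarithmic correction. It also holds for each fixed $j\ne0$, by Eq. (11) and the upper bound $\Delta_j\le{\rm const}\times j^2/N$ of Ref. [7].

We turn to the spin waves, taking $0<|{\bf q}|\le\pi/2$. Let $\omega_n$ denote the excitation energies, and define the moments

$$I_k=\sum_{n\ne0}\omega_n^k\,|\langle n|S^z_{\bf q}|0\rangle|^2 .$$

With $\epsilon_{\bf q}=2-\cos q_x-\cos q_y$, the standard sum rules read

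$$I_{-1}=\chi({\bf q})/2,\qquad I_0=S({\bf q}),\qquad I_1=|E_0|\epsilon_{\bf q}/2 .$$

The Schwarz inequality $I_0^2\le I_1I_{-1}$ and the $T\to0$ limit of Eq. (19) give

$$S({\bf q})\le\frac{|E_0|\sqrt{\epsilon_{\bf q}}}{2\cos(q_x/2)},\qquad \bar\omega_{\bf q}\equiv\frac{I_1}{I_0}\ge\sqrt{\epsilon_{\bf q}}\,\cos(q_x/2). \tag{25}$$

The single-mode energy $\bar\omega_{\bf q}$ therefore has slope at least $1/\sqrt2$ at long wavelengths.

The reverse bounds follow from an uncertainty relation of the kind introduced by Pitaevskii and Stringari [19]. Put $B=(X/N)S^y_{\bf q}$. The spin commutation relations give

$$\langle[S^z_{-\bf q},B]\rangle=-i\left(M_x^2-g/N\right),\qquad B^\dagger=(X/N)S^y_{-\bf q}-iS^z_{-\bf q}/N .$$

Since $\|X/N\|\le1/2$, the vectors $B|0\rangle$ and $B^\dagger|0\rangle$ have norms at most $\sqrt g/2$ and $\sqrt g/2+\sqrt S/N$, respectively. Applying the Schwarz inequality to both terms of the commutator,

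$$M_x^2\le\sqrt{Sg}+(S+g)/N . \tag{26}$$

The last term is $O(1/L)$, by Eqs. (6) and (25) and because $|{\bf q}|\ge2\pi/L$. For large $L$ we therefore have $Sg\ge m_0^4/4$. The upper bound on $g$ now gives a lower bound on $S$, and the new upper bound on $S$ gives a lower bound on $g$. Using also $\chi({\bf q})\ge2I_0^2/I_1$, we find for all large $L$

$$S({\bf q})\asymp|{\bf q}|,\qquad g({\bf q})\asymp1/|{\bf q}|,\qquad\chi({\bf q})\asymp1 . \tag{27}$$

These bounds locate the spectral weight of $S^z_{\bf q}$. The fraction below the energy $a|{\bf q}|$ is at most $a|{\bf q}|I_{-1}/I_0=O(a)$. The fraction above $b|{\bf q}|$ is at most $I_1/(b|{\bf q}|I_0)=O(1/b)$. All but an arbitrarily small part of the weight thus lies in a window linear in $|{\bf q}|$, uniformly in $L$.

Table I compares the explicit bounds with the published QMC estimates.

**Table I.** Proved bounds and the QMC results of Ref. [3]. The last row compares a bound on the single-mode slope with the measured spin-wave velocity.

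| Quantity | Bound | QMC |
|---|---|---|
| $\chi$ | $\le\sqrt6/4<0.613$ | $0.2096(2)$ |
| $L^4(E_1-E_0)$ | $\ge0.6$ | $2.35(2)$ |
| slope of $\bar\omega_{\bf q}$ | $\ge1/\sqrt2$ | $1.134(2)$ |

## VI. Finite-temperature results

At high temperature both $\chi$ and $|E|$ equal $\beta/4$ to leading order. The coefficient in $\chi\le|E|$ therefore cannot be reduced if the bound is to hold at all $T$.

For $TL^2\ll1$, chiral perturbation theory predicts an activated susceptibility proportional to $(TL^2)^{-1}\exp[-c^2/(2\rho TL^2)]$ [2,3]. This form follows from the results of Sec. V, with $c^2/2\rho$ replaced by $N\Delta_1$.

Let $\beta\ge\beta_*$. The probability $p_0$ increases with $\beta$, so Eq. (21) gives $\langle M^2\rangle\ge\frac98e^{-\beta\Delta_1}$. Every state with $M\ne0$ has $\omega_n\ge\Delta_1$, and hence

$$\langle M^2\rangle_\beta\le e^{-(\beta-\beta_*)\Delta_1}\frac{\langle M^2\rangle_{\beta_*}}{p_0(\beta_*)}\le\frac49\,e^{\beta_*\Delta_1}e^{-\beta\Delta_1}.$$

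By Eqs. (6) and (24), $\beta_*\Delta_1$ is bounded as $L\to\infty$. Thus, for large $L$,

$$\chi\asymp\frac1{TL^2}\exp\left[-\frac{N\Delta_1}{TL^2}\right],\qquad N\Delta_1\asymp1,\qquad\text{for } TL^2\le1/\sqrt6 . \tag{28}$$

We can also bound the internal energy. Consider the single-site functional

$$f_r=\exp\left[\frac{i\pi}{2\beta}\int_0^\beta d\tau\,s_r(\tau)\right].$$

Its form is unchanged by the combined spin inversion and complex conjugation in Eq. (16), and Eq. (16) holds for every line of bonds in both lattice directions. The chessboard estimate [15] then states that $|\langle f_r\rangle|^N\le\langle\prod_rf_r\rangle$. The right side equals $\langle\cos(\pi M/2)\rangle$.

From $\cos t\ge1-t^2/2$ and Eqs. (4) and (20),

$$\langle f_r\rangle\ge1-\frac{\pi^2D(0)}{8\beta}\ge1-0.76\,T .$$

Define $W(\beta)=\ln{\rm Tr}\,e^{-\beta(H-NE_0)}\ge0$. Equation (9), together with $-\ln(1-t)\le1.3\,t$ for $0\le t\le0.4$, gives

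$$2W(\beta)-W(2\beta)\le2N/\beta\qquad(\beta\ge2). \tag{29}$$

Apply this at $2^k\beta$, multiply by $2^{-k-1}$, and sum over $k\ge0$. The sum telescopes, with the result $W(\beta)\le4N/(3\beta)$.

The number of states with excitation energy at most $\omega$ is bounded by $e^{\beta\omega+W(\beta)}$. Optimizing $\beta$ gives

$$\#\{n:\omega_n\le\omega\}\le\exp\left(4\sqrt{N\omega/3}\right)\qquad(\omega\le N/3). \tag{30}$$

The number of levels below any fixed multiple of $1/N$ therefore stays bounded as $L\to\infty$, as it does for a rotor.

Finally, $W$ is convex and nonnegative, so

$$N[E(T)-E_0]=-W'(\beta)\le\frac2\beta\,[W(\beta/2)-W(\beta)]\le\frac1\beta\,[2W(\beta/2)-W(\beta)].$$

Equation (29) now yields

$$E(T)-E_0\le4T^2\qquad(T\le1/4) \tag{31}$$

for every even $L\ge4$. This is one power of $T$ weaker than the predicted $T^3$ law [2].

## VII. Summary

We have derived bounds for the square-lattice $S=1/2$ XY model that are uniform in the system size. In units $J=1$, the main results are

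$$\begin{aligned}
\chi(T)&\le|E(T)|\le\sqrt6/4,\\
3/5&\le L^4(E_1-E_0)\le|E_0|/M_x^2,\\
S({\bf q})&\asymp|{\bf q}|,\qquad g({\bf q})\asymp1/|{\bf q}|,\qquad\chi({\bf q})\asymp1 .
\end{aligned}$$

The last line refers to the ground state of large lattices at $0<|{\bf q}|\le\pi/2$. The first excited level is the $j=\pm1$ doublet, so the second line determines the order of the full spectral gap. The finite susceptibility, the size dependence of the lowest rotor levels and the activated form of $\chi$ were supported in Ref. [3] by simulations of finite lattices. They are now established for arbitrarily large $L$.

The bounds fix exponents rather than amplitudes, and QMC remains the better source of numerical values. We have not proved the relation $\chi=\rho/c^2$, the $L^{-3}$ correction to the ground state energy, or the $T^3$ law. Our lower bound on $E_j-E_0$ also grows only linearly with $|j|$. A version of Eq. (19) valid beyond linear response would give the quadratic dependence in Eq. (1).
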